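\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\JJ}{\mathcal J}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\RR}{\mathcal R}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\dd}{\mathsf d}
\newcommand{\e}{\varepsilon}
\newcommand{\br}[1]{[\![#1]\!]}
\newcommand{\cov}{\langle A\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title{Emergent Adler--Bardeen theorem in finite gauge fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study massless lattice fermions in $d+1$ dimensions, $d\ge3$ odd, with a weak short-range interaction such as the exchange of a heavy photon. Chiral and Lorentz symmetry are only emergent. For such models the non-renormalization of the anomaly was known in $d=3$, for one Taylor coefficient of the axial current in an abelian external field. We prove the whole anomalous Ward identity, with arbitrary fermionic insertions, in any smooth $U(N)$ field on the torus. The amplitude and the topological charge of the field are unrestricted, and the allowed range of couplings does not depend on them. In particular 't~Hooft's selection rule survives the interaction. The proof uses a convergent Renormalization Group expansion which is gauge covariant on every scale.
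\end{abstract}

\section{Introduction}

The Adler--Bardeen (AB) theorem \cite{AB} states that interactions do not change the axial anomaly. A lattice generically destroys the symmetries used in its proof, and recovers them only at large distances \cite{NN}. Mastropietro \cite{M20}, building on his work with Giuliani and Porta \cite{GMP}, showed that the anomaly coefficient nevertheless keeps its free value in weakly coupled lattice QED$_{d+1}$, $d=1,3$, with a massive photon. In $d=3$ the result was later extended to Wilson fermions with chiral couplings \cite{M21,M23}. In $d=1$ the ultraviolet problem and the cancellation between flavours have been treated \cite{M22,FMR,BMP}. Also in $d=1$, Porta, Scola and Singh \cite{PSS} have controlled the full non-linear response; they mention Weyl semimetals as a direction for future work.

The results in $d=3$ concern the second derivative of the axial current with respect to an abelian field $A$, at $A=0$. The anomaly, however, is an identity in a {\it finite} field. Its best known consequence is that a field of non-zero topological charge forces a change of chirality \cite{tH}. Such a field cannot be deformed to $A=0$, so no Taylor coefficient gives access to it. Finite fields have been studied for actions quadratic in the fermions \cite{KS,Ke,SS,Ad}, and for Ginsparg--Wilson operators there is an exact lattice identity \cite{HLN,Lu}. These arguments do not cover an interaction that breaks chiral symmetry.

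Here we prove that {\it the full anomalous Ward identity of weakly interacting lattice fermions is that of free Dirac fermions}. The external field is any smooth connection on any Hermitian bundle over the torus, and zero modes are allowed. The result holds for singlet and non-singlet currents, in every even dimension $d+1\ge4$. It covers Wilson fermions and a Euclidean version of the Nielsen--Ninomiya model. For these models we also recover the infinite volume triangle anomaly, and obtain its higher-dimensional analogues. The marginal case $d=1$ is not considered.

In \cite{M20,GMP} the cut-offs break gauge invariance, and a Ward identity is used at the end to determine a finite number of unknown constants. We take instead cut-offs which are functions of the lattice Dirac operator in the external field. Only the curvature then needs to be small, relative to the running scale. The high scales contribute to the axial current a local gauge invariant polynomial, which cannot alter the anomaly, and on the low scales the interaction is negligible. Covariant cut-offs go back to Fujikawa \cite{Fu}, and block transformations for fermions in an external field to \cite{BOS}. The idea that short distances give a regular term constrained by gauge invariance is from \cite{GMP,M20}. The determinant bounds, the tuning of counterterms and the use of derivatives as independent fields are standard, see \cite{GM,GMR}. The new step is the control of the interacting flow uniformly over all fields of small curvature.

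\section{Lattice models and the anomalous Ward identity}

Let $D=d+1=2n$ with $n\ge2$. Let $\gamma_0,\dots,\gamma_d$ be Hermitian Dirac matrices on $\mathbb C^{2^n}$, and let $\gamma_5$ be a Hermitian involution proportional to their product. The external field is a connection $\nabla_\mu=\partial_\mu+A_\mu$, with $A_\mu$ an anti-Hermitian $N\times N$ matrix. Its curvature is $F_{\mu\nu}=[\nabla_\mu,\nabla_\nu]$, and $\DD_c=\gamma_\mu\nabla_\mu$ is the continuum Dirac operator. We call $U(x,y)$ the parallel transport from $y$ to $x$ along the segment.

The Grassmann fields $\psi_x,\bar\psi_x$, $x\in\mathbb Z^D$, have $r$ spin and $N$ colour components. A kernel $k(z)$ acting on spin has symbol $\hat k(p)=\sum_zk(z)e^{ipz}$, and is coupled to $A$ by
\begin{equation}
(k[A]\psi)_x=\sum_zk(z)\,U(x,x+z)\,\psi_{x+z}.
\end{equation}
The free fermions are described by a finite range kernel $\DD$. We assume that $\hat\DD(p)$ is invertible except at finitely many nodes $p_\omega$, and that the nodes together form one Dirac fermion:
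\begin{equation}\label{nodes}
\hat\DD(p_\omega+k)=i\Gamma^\omega_\mu k_\mu+O(k^2),\qquad \bigoplus_\omega\Gamma^\omega_\mu=S_+\gamma_\mu S_-^*,
\end{equation}
with $S_\pm:\mathbb C^{2^n}\to\bigoplus_\omega\mathbb C^r$ unitary. The first example is the Wilson operator
$\hat\DD(p)=\sum_\mu(i\gamma_\mu\sin p_\mu+1-\cos p_\mu)$, with one node and $S_\pm=1$. The second, for $D=4$ and $0<\zeta\le\pi/2$, is
\begin{equation}\label{NN}
\hat\DD(p)=i\sin p_0+\sigma_1\sin p_1+\sigma_2\sin p_2+\sigma_3\Big[\frac{\cos\zeta-\cos p_3}{\sin\zeta}+\sum_{\mu=0}^2(1-\cos p_\mu)\Big].
\end{equation}
It has two Weyl nodes $(0,0,0,\pm\zeta)$ of opposite chirality, with $\Gamma^\pm=(1,-i\sigma_1,-i\sigma_2,\mp i\sigma_3)$. This is a Nielsen--Ninomiya model with discrete time, of the type introduced in \cite{Ka,Wi}.

The action is $S=\bar\psi\,\DD[A]\psi-V^{(0)}$, where
\begin{equation}\label{V0}
V^{(0)}=\bar\psi\,c[A]\psi+V_{\rm int},\qquad
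V_{\rm int}=\sum_{m\ge2}\sum_{\underline x,\underline y}v_m(\underline x,\underline y)\prod_{l=1}^m\bar\psi_{x_l}U(x_l,y_l)\psi_{y_l}.
\end{equation}
Colour indices are contracted inside each factor, and spin indices are contracted with $v_m$. The kernels $v_m$ are translation invariant and, for some fixed $\kappa_0>0$,
\begin{equation}
\sum_{\underline x,\underline y:\ x_1=0}|v_m(\underline x,\underline y)|\,e^{\kappa_0\diam(\underline x,\underline y)}\le\lambda^{m-1}.
\end{equation}
An example is the current-current interaction mediated by a lattice photon whose mass is of the order of the cut-off, which is the regime of \cite{M20} in $d=3$. The finite range counterterm $c$ fixes the position of the nodes, the velocities and the normalization of the field.

To define the axial current, choose finite range scalar kernels $e_\omega$ with $\sum_\omega e_\omega=1$ and $\hat e_\omega(p_{\omega'})=\delta_{\omega\omega'}$. We write $e_\omega$ also for $e_\omega[A]$. For a matrix $M$ on $\bigoplus_\omega\mathbb C^r\otimes\mathbb C^N$ and a colour matrix $b$ we set
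\begin{equation}\label{j5}
\begin{gathered}
O_x(M)=\sum_{\omega,\omega'}(\bar\psi e_\omega^*)_xM_{\omega\omega'}(e_{\omega'}\psi)_x,\qquad M_\mu(b)=S_+\gamma_\mu\gamma_5S_-^*\otimes b,\\
j^5_\mu(x;b)=O_x(\ZZ M_\mu(b)).
\end{gathered}
\end{equation}
The linear map $\ZZ$ is the renormalization of the current. The matrix $M_\mu(b)$ is diagonal in $\omega$, because $S_-\gamma_5S_-^*$ is proportional to a product of matrices $\bigoplus_\omega\Gamma_\mu^{\omega*}\Gamma^\omega_\nu$.

We keep the interaction fixed in lattice units and let the external field vary slowly; this is the analogue of the small momentum limit of \cite{M20}. Let $A$ be a smooth connection on a Hermitian bundle $E$ of rank $N$ over $\mathbb R^D/\mathbb Z^D$. We consider the model on $\mathbb Z^D/L\mathbb Z^D$ in the field $A^a(x)=aA(ax)$, where $a=1/L$ and $L$ is such that $Lp_\omega\in2\pi\mathbb Z^D$. Continuum spinors are mapped to the lattice by
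\begin{equation}
(I_\pm u)(x)=\sum_\omega e^{ip_\omega x}(S_\pm u(x))_\omega .
\end{equation}
For a smooth $E$-valued spinor $f$, with $f^a(x)=f(ax)$, the smeared fields are
\begin{equation}
\Psi(f)=a^{D-d/2}\sum_x(I_-f^a)(x)^*\psi_x,\qquad \bar\Psi(f)=a^{D-d/2}\sum_x\bar\psi_x(I_+f^a)(x).
\end{equation}
We denote by $X$ a polynomial in finitely many of them. For a smooth Hermitian section $\alpha$ of ${\rm End}\,E$, the chiral rotation $\delta_\alpha$ is the derivation which replaces $f$ by $\alpha\gamma_5f$, both in $\Psi(f)$ and in $\bar\Psi(f)$.

In the continuum $\Psi(f)=\int f^*\Psi$ and $\bar\Psi(f)=\int\bar\Psi f$. Let $\Pi$ be the projection on $\ker\DD_c$, and let $\varphi_i$ be an orthonormal basis of this kernel. The free Dirac integral, including its zero modes, is
\begin{equation}\label{cont}
\br X_c=\EE_c\big(e^{\sum_i\bar\Psi(\varphi_i)\Psi(\varphi_i)}X\big),
\end{equation}
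where $\EE_c$ is the Gaussian expectation with propagator $G_c=(\DD_c+\Pi)^{-1}$. The anomaly density is the colour matrix
\begin{equation}
q=\frac1{(4\pi)^nn!}\tr_{\rm spin}\Big[\gamma_5\big(\tfrac12\gamma_\mu\gamma_\nu F_{\mu\nu}\big)^n\Big],\qquad\int\tr q=\ind\DD_c .
\end{equation}
For $D=4$ and $\gamma_5=\gamma_0\gamma_1\gamma_2\gamma_3$ it equals $\frac1{32\pi^2}\e_{\mu\nu\rho\sigma}F_{\mu\nu}F_{\rho\sigma}$.

Finally, a {\it local current} $K_\mu(y;b)$ is a gauge invariant polynomial with constant coefficients in the matrices $\nabla^kF(y)$ and $b$. It is required to be linear in $b$ and of dimension at most $d$, where $\nabla^kF$ has dimension $k+2$. Given a local current $K_a$, which may depend on $a$, we put
\begin{equation}
\JJ_a(\alpha)=a^D\sum_{x,\mu}\Big[a^{-d}j^5_\mu\big(x;\nabla_\mu\alpha(ax)\big)-K_{a,\mu}\big(ax;\nabla_\mu\alpha(ax)\big)\Big].
\end{equation}

\begin{theorem}
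Let $\theta=1/(2D(D+4))$. There is $\lambda_0>0$ such that for $\lambda\le\lambda_0$ one can choose $c=O(\lambda)$, $\ZZ=1+O(\lambda)$ and local currents $K_a$ with the following properties. None of $\lambda_0,c,\ZZ,K_a$ depends on $E$ or $A$.

{\rm(i)} For every $E$ and $A$, and small $a$, there are constants $\NN_a\ne0$ such that $\br{\,\cdot\,}_a=\NN_a^{-1}\int d\bar\psi\,d\psi\,e^{-S}(\,\cdot\,)$ satisfies, for all $X$ and $\alpha$,
\begin{align}
\br X_a&=\br X_c+O(a^\theta),\label{main1}\\
\br{\JJ_a(\alpha)X}_a&=\br{\delta_\alpha X}_a-2\Big(\int\tr\alpha q\Big)\br X_a+O(a^\theta).\label{main2}
\end{align}
The constants in the errors depend on $A$, $X$ and $\alpha$.

{\rm(ii)} For Wilson fermions with kernels $v_m$ invariant under the hypercubic group, reflections included, $K_a=0$.

{\rm(iii)} Let $N=1$, and let $A,\alpha$ be smooth with compact support in $\mathbb R^D$. Let $\langle\cdot\rangle_{t,L}$ be the normalized expectation in the field $tA^a$, on a torus whose side $L$ is now independent of $a$. Choose boundary phases that keep the allowed momenta at distance at least $1/L$ from the nodes. Then
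\begin{equation}\label{main3}
\lim_{L\to\infty}\frac{\partial^n}{\partial t^n}\Big|_{t=0}\,a\sum_{x,\mu}\big\langle j^5_\mu(x;\partial_\mu\alpha(ax))\big\rangle_{t,L}=-2\,n!\int\alpha q+O(a^{\theta/(3n+1)}).
\end{equation}
\end{theorem}

In \eqref{main2} the term $\br{\delta_\alpha X}_a$ has coefficient one, so the fermions have unit axial charge. With this normalization the anomalous term does not depend on the interaction. If there are no zero modes, the choice $X=1$ gives, in the sense of distributions,
\begin{equation}\label{eq}
\nabla_\mu\big(a^{-d}\langle j^5_\mu\rangle_A-K_{a,\mu}\big)=2q+O(a^\theta).
\end{equation}
For $D=4$ this contains the triangle, the non-abelian square and pentagon, and the absence of any further non-linear term.

The subtraction $K_a$ cannot imitate the anomaly, since it drops out for $\alpha=1$ while $\int\tr q$ does not. For $D=4$ and $N=1$ it is affine in $A$, so it only removes the equilibrium current and a local linear response.

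Taking $\alpha=1$ gives an index theorem for the interacting model. If $X$ is a product of fields with $\gamma_5f=\pm f$, then $\br X_a=O(a^\theta)$ unless the sum of the signs equals $2\ind\DD_c$. On the other hand, $X=\prod_i\bar\Psi(\varphi_i)\Psi(\varphi_i)$ has $\br X_a=\pm1+O(a^\theta)$, so \eqref{main2} is not empty in any topological sector.

For $D=4$ and $A=i\mathsf A$, the main term of \eqref{main3} is $\frac1{2\pi^2}\int\alpha\,\e_{\mu\nu\rho\sigma}\partial_\mu\mathsf A_\nu\partial_\rho\mathsf A_\sigma$. This is the $d=3$ anomaly formula of \cite{M20}, for our models. We have not optimized $\theta$, and for this single coefficient better error bounds are known, see e.g.\ \cite{M23}.

The covariant Renormalization Group is constructed in \S3. Parts (i) and (ii) are proved in \S4 and part (iii) in \S5. Open problems are listed in \S6.

\section{Covariant Renormalization Group}

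In this section $A$ is a smooth connection on $\mathbb R^D$ in lattice units, and the scales are integers $h\le0$. We call $A$ {\it $h$-admissible} if $\|F\|_\infty\le\e_*2^{2h}$, with $\e_*$ a small constant.

We shall differentiate along smooth families $A_t$ up to order $\bar k$, where $\bar k=1$ or $\bar k=D$. We set $\sigma=0$ in the first case and $\sigma=1$ in the second. A family is {\it $\bar h$-tame} if it is $\bar h$-admissible and
\begin{equation}
|\partial_t^kA_t(x)|\le2^{\bar h}w(x)^k\quad(1\le k\le\bar k),\qquad w\equiv1\ \text{ or }\ w(x)=1+2^{\bar h}|x-x_0|.
\end{equation}
Every bound on $t$-derivatives at scale $h$ refers to such a family with $\bar h\le h$, and we write $\e_h=2^{\bar h-h}$. By Duhamel's formula, the transport along a path of length $\ell$ starting at $x$ satisfies
\begin{equation}\label{dU}
|\partial_t^kU|\le C\,2^{\bar h}\ell\,(1+2^{\bar h}\ell)^{2k}w(x)^k .
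\end{equation}
We also use that the holonomy of a loop differs from $1$ by at most $C\|F\|_\infty$ times the area of a spanning disc.

\paragraph{Propagators.}
Let $(T_\mu\psi)_x=U(x,x+\hat\mu)\psi_{x+\hat\mu}$. The lattice derivatives adapted to the nodes are
\begin{equation}
\dd_i=(T_\mu-e^{ip_{\omega,\mu}})\,e_\omega,\qquad i=(\mu,\omega),\quad|i|=1 .
\end{equation}
At $A=0$ their symbols vanish at all nodes. We also put $\dd_0=1$ and $|0|=0$. The components of $(\dd_i\psi)_x$ and $(\bar\psi\dd_i^*)_x$ are all denoted by $\psi_z$, where the label $z$ contains $x$, $i$ and the other indices. The weight of such a field on scale $h$ is
\[
b_h(z)=2^{dh/2}\,2^{7h|i|/8}.
\]
Define
\[
H=\begin{pmatrix}0&\DD[A]^*\\ \DD[A]&0\end{pmatrix},\qquad\chi(s)=(1+s^2)^{-D-2}.
\]
The single scale propagators are the upper right blocks
\begin{equation}
g^{(0)}=\Big[\frac{1-\chi(2H)}H\Big]_{12},\qquad g^{(h)}=\Big[\frac{\chi(2^{-h}H)-\chi(2^{1-h}H)}H\Big]_{12}\quad(h<0).
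\end{equation}
They are gauge covariant, and they are defined even if $H$ is not invertible. We write $g^{(h)}(z,z')$ for the corresponding covariance of the fields $\psi_z$, and $\EE_h$ for the expectation. Let $\FF$ be the set of bounded rational functions with poles only in $\{\pm i,\pm i/2\}$. Let $\FF_0$ consist of those which are $O(s^{-2D-4})$ at infinity.

\begin{lemma}\label{prop}
Let $\e_*$ and $\kappa<\kappa_0/2$ be small enough, $A$ be $h$-admissible and $\rho=2^h$. Then
\begin{align}
\sum_y|(\dd_i\phi(H/\rho))(x,y)|&\le C_\phi\,(\rho(1+|h|))^{|i|},&&\phi\in\FF,\label{l1}\\
|(\dd_i\phi(H/\rho)\dd_{i'}^*)(x,y)|&\le C_\phi\,\rho^D(\rho(1+|h|))^{|i|+|i'|}e^{-2\kappa\rho|x-y|},&&\phi\in\FF_0.\label{linf}
\end{align}
Moreover, for $0\le k\le\bar k$,
\begin{equation}\label{gb}
|\partial_t^kg^{(h)}(z,z')|\le C\,\e_h^{\min(k,1)}w(x)^k\,b_h(z)b_h(z')\,e^{-2\kappa\rho|x-x'|},
\end{equation}
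and $g^{(h)}(z,z')=\langle u_z,v_{z'}\rangle$ with $\|u_z\|,\|v_z\|\le C_0b_h(z)$. The same holds on a torus of side $L\ge1/\rho$, with the torus distance and $w\equiv1$.
\end{lemma}

\begin{proof}
Let $R=(H-i\rho)^{-1}$; the other poles are treated in the same way. At $A=0$ the symbol of this resolvent $R^0$ is analytic for $|{\rm Im}\,p|\le c_1\rho$. There the $k$-th derivatives of the symbol of $\dd_iR^0$ are bounded by $C_k(\rho+\min_\omega|p-p_\omega|)^{|i|-1-k}$, by \eqref{nodes}. Shifting the contour and integrating by parts on dyadic shells around the nodes gives
\[
|\dd_iR^0(x)|\le C(1+|x|)^{1-D-|i|}e^{-c_1\rho|x|}.
\]
We use $R^0[A]$ as a parametrix. In $(H-i\rho)R^0[A]-1$ each term contains the holonomy, minus $1$, of a triangle of area $O(1+|x-y|)$. The kernel of this operator is therefore at most
\[
C\|F\|_\infty(1+|x-y|)^{2-D}e^{-c_1\rho|x-y|},
\]
and so is the kernel of $\dd_i(R^0[A])-(\dd_iR^0)[A]$. With the weight $e^{2\kappa\rho|x-y|}$ this function has $\ell^1$ norm at most $C\e_*$, so the Neumann series for $R$ converges.

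It follows that $|\rho R(x,y)|\le\tau(x-y)e^{-2\kappa\rho|x-y|}$, where $\|\tau\|_{\ell^p}\le C_p\rho^{D(1-1/p)}$ for $1\le p<D/(D-1)$. For $|i|=1$ the operator $\rho\,\dd_iR$ has a bound of the same form, with $\|\tau\|_{\ell^1}\le C\rho(1+|h|)$. Partial fractions now give \eqref{l1} for $i=0$, and for $|i|=1$ if $\phi(\infty)=0$; we assert and use it only in these cases.

By Young's inequality with $p=1+1/D$, the kernel of $(\rho R)^{D+1}$ is at most $C\rho^De^{-2\kappa\rho|x-y|}$. For $\phi\in\FF_0$ we have $\phi(H/\rho)=(\rho R)^{D+2}\tilde\phi(H/\rho)(\rho R)^{D+2}$ with $\tilde\phi\in\FF$. This gives \eqref{linf}. The rows and columns of the outer factors give the Gram vectors, since $\rho(1+|h|)\le C\rho^{7/8}$. For $g^{(0)}$, where $\rho=1$, the weighted $\ell^1$ bound already implies all the others.

For the derivatives we use $\partial_tR=-R(\partial_tH)R$. By \eqref{dU}, $\partial_t^kH$ and $\partial_t^k\dd_i$ have finite range and size $C\e_h\rho\,w^k$, and \eqref{gb} follows. On the torus one sums each factor over images.
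\end{proof}

\paragraph{Integration of one scale.}
A {\it potential} is a sum $V=\sum_m\sum_{\underline z}V_m(\underline z)\psi_{z_1}\cdots\psi_{z_m}$ over even $m\ge2$, with antisymmetric kernels. Different kernels can represent the same polynomial, and norms refer to the kernels. With $B$ a large constant, let
\begin{equation}
\|V\|_h=2^{-Dh}\sum_m\sup_x\sum_{\underline z:\ x_1=x}|V_m(\underline z)|\,e^{\kappa2^h\diam(\underline x)}\prod_{l=1}^mBb_h(z_l),\qquad
[V]_h=\sum_{k=1}^{\bar k}\|w(x_1)^{-k}\partial_t^kV\|_h .
\end{equation}
An {\it insertion} $O$ at $x_0$ has the same form. In $\|O\|_h$ the prefactor is $2^{-dh}$, all labels are summed, and $x_0$ is included in the diameter. We set $[O]_h=\sum_{k=1}^{\bar k}\|\partial_t^kO\|_h$. Primed norms have $B/2$ and $3\kappa/4$ in place of $B$ and $\kappa$. Since $d\ge3$, for $h<j$ we have
\begin{equation}\label{scal}
\|V_{\ge4}\|_h\le16\cdot2^{-2(j-h)}\|V\|'_j,\qquad\|V_2\|_h\le4\cdot2^{j-h}\|V\|_j',\qquad\|O_2\|_h\le4\|O\|'_j .
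\end{equation}
The first bound also holds for $O_{\ge4}$, and all of them hold for $[\,\cdot\,]$. Until $B$ is fixed, $C$ denotes constants independent of $B$, and $C_B$ constants which may depend on it.

Let $\EE_h$ act on a field $\psi'$, and define $W$, $\Theta$ and $J$ by
\begin{equation}\label{step}
\log\EE_he^{V(\psi+\psi')}={\rm const}+V+W,\qquad\frac{\EE_h(Oe^V)(\psi+\psi')}{\EE_he^{V(\psi+\psi')}}=J+O+\Theta .
\end{equation}
Here $J$ is a number, and $W,\Theta$ have no constant term. On $\mathbb Z^D$ the left-hand sides stand for their expansions in truncated expectations.

\begin{lemma}\label{one}
If $B$ is large and $\|V\|_h+[V]_h$ is small, the expansions converge. Omitting the index $h$,
\begin{align*}
\|W\|'&\le CB^{-2}\|V_{\ge4}\|+C\|V\|^2,\\
[W]'&\le CB^{-2}\big([V_{\ge4}]+\e\|V_{\ge4}\|\big)+C\big(\|V\|+\sigma[V]\big)\big([V]+\e\|V\|\big),\\
\|\Theta\|'&\le CB^{-2}\|O_{\ge4}\|+C\|V\|\|O\|,\\
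[\Theta]'&\le CB^{-2}\big([O_{\ge4}]+\e\|O_{\ge4}\|\big)+C\big(\|V\|+[V]\big)[O]+C\big([V]+\e\|V\|\big)\|O\|,\\
|J-\EE_hO_2|&\le C2^{dh}\big(\|O_{\ge4}\|+\|V\|\|O\|\big),\\
|\partial_t^kJ|&\le C2^{dh}\big([O]+([V]+\e)\|O\|\big),\qquad1\le k\le\bar k .
\end{align*}
\end{lemma}

\begin{proof}
We use the Brydges--Battle--Federbush formula, see \cite{GM,GMR}. It states that the truncated expectation of $p$ even monomials equals
\begin{equation}\label{BBF}
\sum_T\pm\prod_{(z,z')\in T}g(z,z')\int dP_T(s)\,\det\big[s_{l(z)l(z')}\,g(z,z')\big].
\end{equation}
Here $T$ is a set of $p-1$ contractions forming a tree on the monomials, and $l(z)$ is the monomial containing $z$. The measure $dP_T$ is a probability measure on Gram matrices of unit vectors, and the determinant involves the fields not in $T$. By the Gram--Hadamard inequality, the determinant and its minors are bounded by the product of the norms of the Gram vectors. For later use we allow the Gram constant $2C_0$.

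We expand a $t$-derivative of an $m\times m$ determinant in minors. There are at most $Cm^{2\bar k}\le C'4^m$ terms, and by \eqref{gb} each has a factor $\e_h$. So in all cases a field in the determinant costs at most $4C_0b_h(z)$.

Let $\ell$ be the sum of the diameters of the monomials and of the lengths of the tree lines. It bounds the diameter of the term, and $w$ varies within the term by at most a factor $1+2^h\ell$. Powers of this factor are absorbed by the decay $e^{-\kappa2^h\ell/4}$ not used in the primed norm. Summing the positions from the leaves of $T$, each line gives $C2^{-Dh}$ times the weights $b_h$ of its ends. This cancels the factor $2^{Dh}$ of a vertex.

A monomial with $m$ fields and $k$ tree lines allows at most $k!\binom mk$ choices of their ends. By Cayley's formula the sum of $\prod_lk_l!$ over trees is at most $C^pp!$. Each field is external, in the determinant or in the tree, so its total weight is $(B/2+4C_0+1)b_h\le Bb_h$. The term of order $p$ is therefore at most $(C\|V\|)^p$, or $C\|O\|(C\|V\|)^{p-1}$ if one vertex is $O$.

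For the derivatives, Leibniz' rule adds a factor $C^p$. Either all derivatives act on propagators, which gives $\e_h$, or some norms $\|\cdot\|$ are replaced by $[\,\cdot\,]$. If $\bar k=1$ only one norm is replaced.

Finally, a term with $p=1$ in $W$ or $\Theta$ has at least two external and two contracted fields. It thus comes from $V_{\ge4}$ or $O_{\ge4}$, and leaves an unused factor $(8C_0/B)^2$.
\end{proof}

\paragraph{Localization.}
Fix a space $\PP$ of finite range kernels on which $c\mapsto(\hat c(p_\omega),\partial\hat c(p_\omega))_\omega$ is a linear bijection. Put
\[
|c|_h=\max_\omega\big(2^{-h}|\hat c(p_\omega)|+|\partial\hat c(p_\omega)|\big).
\]
Let $Q$ be a translation invariant quadratic potential at $A=0$, of type $\bar\psi\psi$ and trivial on colour. We call $\LL Q$ the element of $\PP$ whose symbol has the same values and gradients at the nodes as that of $Q$. We call $Q\cov$ the covariant potential obtained by replacing the translation by $y$ with $T^y=T_0^{y_0}\cdots T_d^{y_d}$. For a quadratic insertion $P$ at $A=0$ we define $P\cov$ similarly, transporting both fields to $x_0$.

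\begin{lemma}\label{loc}
Let $h<j$ and let $A$ be $h$-admissible. There are identities between polynomials
\[
Q\cov=\bar\psi(\LL Q)[A]\psi+\RR Q,\qquad P\cov=O_{x_0}(\LL P)+\RR P,
\]
with $|\LL Q|_j\le C\|Q\|_j'$ and $|\LL P|\le C\|P\|_j'$. The remainders have gauge covariant kernels, linear in $Q$ and $P$, with
\begin{gather*}
\|\RR Q\|_h\le C_B2^{3h/4-j}\|Q\|'_j,\qquad[\RR Q]_h\le C_B\e_h2^{-j}\|Q\|'_j,\\
\|\RR P\|_h+\e_h^{-1}[\RR P]_h\le C_B2^{7h/8-j}\|P\|_j' .
\end{gather*}
For $c\in\PP$ and $h\le0$, the polynomial $\bar\psi c[A]\psi$ has a covariant kernel with $\|\cdot\|_h+\e_h^{-1}[\,\cdot\,]_h\le C_B2^{-h/8}|c|_h$.
\end{lemma}

\begin{proof}
Let $\mathsf u$ be a word of length $\ell$ in the non-commuting operators $T_\mu^{\pm1}$, and let $\mathsf u(p)$ be its symbol at $A=0$. Write $\mathsf u-\mathsf u(p_\omega)$ as a telescopic sum over the letters, as in Fox's free calculus \cite{Fo}. Multiplying on the right by $e_\omega$ and summing over $\omega$ gives the first of the identities
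\begin{equation}\label{fox}
\mathsf u=\sum_\omega\mathsf u(p_\omega)e_\omega+\sum_{|i|=1}\mathsf u_i\dd_i=\sum_\omega\mathsf u(p_\omega)e^*_\omega+\sum_{|i|=1}\dd_i^*\mathsf u'_i .
\end{equation}
The second follows by taking adjoints. Here $\mathsf u_i,\mathsf u_i'$ are sums of at most $\ell$ subwords with coefficients of modulus one. The identities are exact for every $A$.

Write $Q=\sum Q^{ii'}(y)\,\bar\psi\dd_i^*T^y\dd_{i'}\psi$, so that
\[
\sum_y|Q^{ii'}(y)|\,e^{3\kappa2^j|y|/4}\le C2^{j(1-|i|-|i'|)}\|Q\|_j'.
\]
This gives the bound on $\LL Q$. Apply \eqref{fox} on each side which has no derivative. Each use costs a factor $|y|$, that is $C2^{-j}$ after reducing the decay rate to $\kappa2^{j-1}$. We obtain terms with two derivative fields and total coefficient $C2^{-j}\|Q\|_j'$. Their norm on scale $h$ has the factor $2^{-h}2^{7h/4}=2^{3h/4}$, as claimed. The other terms are combinations of $e_\omega$, $e_\omega^*\dd_i$ and $\dd_i^*e_\omega$, with constant coefficients $O(\|Q\|_j')$.

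After subtracting $\LL Q$, these last terms have a symbol which vanishes to second order at the nodes. By \eqref{fox} the symbols of the $\dd_i$ generate the ideal of trigonometric polynomials vanishing at the nodes. The square of this ideal consists of those vanishing to second order. At $A=0$ the difference is thus $\sum\dd_i^*r_{ii'}\dd_{i'}$, with $r_{ii'}$ of fixed finite range and size $O(\|Q\|_j')$. For $A\ne0$ the same holds with $r_{ii'}[A]$, up to a finite range kernel of size $C\|F\|_\infty\|Q\|_j'$. The norm of this kernel is at most $C_B2^h\|Q\|_j'$. All the bounds on $t$-derivatives follow from \eqref{dU}.

For $P$, we apply \eqref{fox} to the term without derivatives, and stop as soon as one derivative appears. What is left is $O_{x_0}(\LL P)$, where $\LL P$ is the Fourier transform of $P$ at the pairs of nodes. The remainder loses at most $2^{-j}$ and gains $2^{7h/8}$.

For $c$, we write $c=\sum_\omega\hat c(p_\omega)e_\omega+\sum_ir_i\dd_i$ at $A=0$, with $|r_i|\le C|c|_h$. The error for $A\neq0$ is treated as before.
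\end{proof}

\paragraph{The flow.}
Let $W^{(j)},\Theta^{(j)},J^{(j)}$ be obtained from $V^{(j)},O^{(j)}$ by \eqref{step} on scale $j$. Let $Q^{(j)}$ and $P^{(j)}$ be the values of $W_2^{(j)}$ and $\Theta_2^{(j)}$ at $A=0$. We define recursively
\begin{align}
V^{(h)}&=\bar\psi c_h[A]\psi+V_{\rm int}+\sum_{j>h}\Big(W^{(j)}_{\ge4}+\RR Q^{(j)}+\big(W^{(j)}_2-Q^{(j)}\cov\big)\Big),\label{Vh}\\
O^{(h)}&=O_{x_0}(M_h)+\sum_{j>h}\Big(\Theta^{(j)}_{\ge4}+\RR P^{(j)}+\big(\Theta^{(j)}_2-P^{(j)}\cov\big)\Big),\label{Oh}
\end{align}
with $M_{h-1}=M_h+\LL P^{(h)}$. All the kernels are gauge covariant. If
\begin{equation}\label{beta}
c_0=c,\qquad c_{h-1}=c_h+\LL Q^{(h)},
\end{equation}
then $V^{(h-1)}=V^{(h)}+W^{(h)}$ and $O^{(h-1)}=O^{(h)}+\Theta^{(h)}$ as polynomials. In that case \eqref{Vh} and \eqref{Oh} are the effective potential and the effective current of the model.

To compare $A$ with the zero field near a point, take that point as the origin and use the radial gauge $y_\mu A_\mu(y)=0$. The {\it radial family} is
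\begin{equation}\label{rad}
A_{t,\nu}(y)=tA_\nu(ty)=\int_0^ts\,y_\mu F_{\mu\nu}(sy)\,ds,\qquad0\le t\le1 .
\end{equation}
It joins $0$ to $A$. Its curvature is $t^2F(ty)$, so it is admissible whenever $A$ is.

\begin{proposition}\label{flow}
For small $\lambda$ one can choose $c=O(\lambda)$ and $\ZZ=1+O(\lambda)$ so that the following holds. If $O^{(0)}=O_{x_0}(\ZZ M)$ with $|M|\le1$, and $A$ is $h$-admissible, then
\begin{gather}
\|V^{(h)}\|_h\le C\lambda2^{3h/4},\qquad[V^{(h)}]_h\le C\lambda\e_h,\label{f1}\\
\|O^{(h)}-O_{x_0}(M)\|_h\le C\lambda2^{h/2},\qquad[O^{(h)}]_h\le C\e_h,\label{f2}\\
|J^{(h)}-\EE_hO_{x_0}(M)|\le C\lambda2^{(d+1/2)h},\qquad|\partial_t^kJ^{(h)}|\le C2^{dh}\quad(k\le D).\label{f3}
\end{gather}
\end{proposition}

\begin{proof}
We first prove by induction, with $u=C_B\lambda$, that
\begin{equation}\label{ind}
\|W^{(j)}\|'_j\le u\,2^{3j/2},\qquad[W^{(j)}]'_j\le u\,\e_j\big(2^{3j/4}+\sigma\e_j\big).
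\end{equation}
The induction runs simultaneously over all admissible fields, all tame families and both values of $\bar k$. Let $C_1$ be such that the first bound, for all $j\le h$, implies $\sum_{j\le h}|\LL Q^{(j)}|_j\le C_1u2^{3h/2}$. For the moment $(c_h)$ is any sequence with $|c_h|_h\le4C_1u2^{3h/2}$.

Assume \eqref{ind} for $j>h$. By \eqref{scal} and \eqref{dU},
\begin{equation}\label{quart}
\|V^{(h)}_{\ge4}\|_h\le(C_B\lambda+Cu)2^{3h/2},\qquad[V^{(h)}_{\ge4}]_h\le(C_B\lambda+Cu)\,\e_h\big(2^{3h/4}+\sigma\e_h\big).
\end{equation}
The main point is the last term of \eqref{Vh}. By covariance, the sum of its kernel with one point fixed at $x$ can be estimated in the radial gauge at $x$. The family \eqref{rad} has $|\partial_tA_t(y)|\le C\|F\|_\infty|y-x|$. It is therefore $j$-tame with $\bar k=1$ and $x_0=x$, once $t$ is rescaled by $C\|F\|_\infty2^{-2j}$. Integrating the second bound in \eqref{ind} over $t$, we see that $W_2^{(j)}-Q^{(j)}$, with one point fixed at $x$, has size $Cu2^{3j/4}\|F\|_\infty2^{-2j}$ on scale $j$. The same is true for $Q^{(j)}\cov-Q^{(j)}$, because in this gauge the transport from $y$ to $x$ is $1+O(\|F\|_\infty|y-x|^2)$. Using $\|F\|_\infty\le2^{2h}$ and \eqref{scal},
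\begin{equation}\label{key}
\sum_{j>h}\|W^{(j)}_2-Q^{(j)}\cov\|_h\le Cu\sum_{j>h}2^{j-h}\,2^{2(h-j)}\,2^{3j/4}\le Cu\,2^{3h/4}.
\end{equation}
For the derivatives no cancellation is needed. Since $2^{j-h}\e_j=\e_h$,
\[
\sum_{j>h}\big([W_2^{(j)}]_h+[Q^{(j)}\cov]_h\big)\le Cu\,\e_h\sum_{j>h}\big(2^{3j/4}+\e_j\big)\le Cu\,\e_h .
\]
Together with Lemma \ref{loc} and $\sum_j2^{-j}2^{3j/2}<\infty$, this gives
\[
\|V^{(h)}\|_h\le C_B(\lambda+u)2^{3h/4},\qquad[V^{(h)}]_h\le C_B(\lambda+u)\e_h .
\]
Lemma \ref{one} now yields \eqref{ind} for $j=h$, with $u$ replaced by $CB^{-2}(C_B\lambda+Cu)+C_B(\lambda+u)^2$. This is at most $u$ if we fix first $B$ large, then $u/\lambda$ large, and finally $\lambda$ small. From now on constants may depend on $B$.

At $A=0$ consider the map $(c_h)\mapsto(-\sum_{j\le h}\LL Q^{(j)})$, in the norm $\sup_h2^{-3h/2}|c_h|_h$. It is analytic, and it sends the ball of radius $4C_1u$ into the ball of radius $C_1u$. By Cauchy's estimate it is a contraction on the smaller ball. Its fixed point satisfies \eqref{beta} and defines $c$. This proves \eqref{f1}.

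For the insertion take $|M_0|\le1$, and assume for $j>h$ that
\[
\|\Theta^{(j)}\|_j'\le v2^{3j/4},\qquad[\Theta^{(j)}]_j'\le v\e_j .
\]
Then $\|O^{(h)}_{\ge4}\|_h\le Cv2^{3h/4}$ and $[O^{(h)}_{\ge4}]_h\le Cv\e_h$, with constants independent of $B$. By Lemma \ref{loc} we also have $\|O^{(h)}\|_h+\e_h^{-1}[O^{(h)}]_h\le C_B(1+v)$. Lemma \ref{one} and \eqref{f1} close this induction with $v=O(\lambda)$.

Hence $M_h=M_{-\infty}+O(\lambda2^{3h/4})$. The map $M_0\mapsto M_{-\infty}$ is linear, equal to $1+O(\lambda)$, and commutes with colour rotations. We define $\ZZ$ as its inverse. The terms $\RR P^{(j)}$ add up to $O(\lambda2^{5h/8})$. Finally, the direct bound and the radial family give
\[
\|\Theta_2^{(j)}-P^{(j)}\cov\|_h\le C\lambda\min\big(2^{3j/4},2^{2(h-j)}\big)\le C\lambda\,2^{j/16}\,2^{h/2},
\]
which is summable in $j$. This proves \eqref{f2}, and \eqref{f3} follows from Lemma \ref{one}.
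\end{proof}

\begin{lemma}\label{tor}
Consider a connection on a bundle over the torus of side $L$, lifted to $\mathbb R^D$, and a scale $2^h\ge L^{\theta-1}$ on which it is admissible. The effective potential and current of the torus model are represented by kernels on $\mathbb Z^D$ which differ in norm from $V^{(h)},O^{(h)}$ by $O(L^{-p})$, for every $p$. The same holds for $J^{(h)}$, and for the derivatives along tame families with $w\equiv1$ on a fixed bundle.
\end{lemma}

\begin{proof}
A kernel on $\mathbb Z^D$ which is covariant under the periods defines a polynomial on the torus, by summing its first point over a fundamental domain. The torus propagator $g_L^{(j)}$ is the sum of $g^{(j)}$ over images. In \eqref{BBF} the tree has no loops, so the sums over images in its lines can be absorbed in the positions of the vertices. The torus step is thus the step on $\mathbb Z^D$ with $g^{(j)}_L$ in the determinant only.

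Terms of total length $\ell>L/2$ are $O(e^{-c_22^jL})$, by the unused decay. In the other terms each entry of the determinant changes by $O(e^{-c_22^jL})b_j(z)b_j(z')$. We interpolate linearly between $g^{(j)}$ and $g_L^{(j)}$, which preserves the Gram bound, and expand the derivative in minors. Moreover the series of Lemma \ref{one} is Lipschitz in $V$ and linear in $O$.

Represent the torus potential as $V^{(h)}+\sum_{j>h}(W_L^{(j)}-W^{(j)})$, with $W_L^{(j)}$ the increment on the torus, and similarly for the current. By \eqref{scal} the norms $\eta_h$ of the differences obey
\[
\eta_h\le C\sum_{j>h}2^{j-h}\big(\eta_j+e^{-c_22^jL}\big).
\]
Hence $\eta_h\le C^{|h|}e^{-c_2L^\theta}$, and $|h|\le\log_2L$.
\end{proof}

\section{Anomaly non-renormalization; finite fields}

We fix $E$ and $A$ as in part (i), and constants may now depend on $A$. Let $h_*$ be defined by $a^{1-\theta}\le2^{h_*}<2a^{1-\theta}$. We write $J_\mu^{(h)}(x;b)$ for $J^{(h)}$ with $x_0=x$ and $M=M_\mu(b)$.

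\paragraph{The scales above $h_*$.}
The field $A^a$ has $|\nabla^kF|\le Ca^{k+2}$ for $k\le D$. In the radial gauge, radial derivatives are covariant derivatives. The radial family of $A^a$ at $x$ therefore satisfies, for $h>h_*$,
\[
|\partial_t^kA_t(y)|\le C\,2^h\big(a2^{-h}\big)^k\big(1+2^h|y-x|\big)^k,\qquad1\le k\le D .
\]
It is $h$-tame once $t$ is rescaled by $Ca2^{-h}$. By \eqref{f3}, $|\partial_t^DJ^{(h)}|\le C2^{dh}(a2^{-h})^D=Ca^D2^{-h}$. Taylor's formula between $t=0$ and $t=1$ gives
\begin{equation}\label{UV}
\sum_{h>h_*}J^{(h)}_\mu(x;b)=a^dK_{a,\mu}(ax;b)+O(a^{d+\theta}),\qquad
a^dK_{a,\mu}:=\sum_{h>h_*}\sum_{k=0}^d\frac1{k!}\,\partial_t^kJ^{(h)}_\mu\Big|_{t=0}.
\end{equation}
At $t=0$ we have $\partial_tA_t=0$. For $k\ge2$, $\partial_t^kA_t$ is a homogeneous polynomial in $y-x$ whose coefficients are linear in $\nabla^{k-2}F(x)$. By Leibniz' rule, $\partial_t^kJ^{(h)}|_{t=0}$ is a sum of multilinear expressions in $\partial_t^{k_1}A_t,\partial_t^{k_2}A_t,\dots$ with $\sum k_i=k$. Their coefficients are convergent sums computed at $A=0$. So this derivative is a polynomial of dimension $k$ with constant coefficients, and it is gauge invariant because $J^{(h)}$ is. Thus $K_a$ is a local current independent of $E$ and $A$.

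\paragraph{Proof of (ii).}
The hypercubic group acts on spinors by unitaries implementing $\gamma_\mu\to\pi_{\mu\nu}\gamma_\nu$, with $\pi$ a signed permutation matrix. Take for $\PP$ the span of $1$ and $\sin p_\mu$ with matrix coefficients, which is an invariant space. The polynomials $W,\Theta$, the number $J$ and the maps $\LL$ do not depend on the kernels chosen to represent their arguments. The contraction which defines $c$ therefore preserves invariant sequences. So $c$ is invariant, $\ZZ$ commutes with the group, and $J^{(h)}_\mu$ transforms as a pseudovector.

Write $K_{a,\mu}$ as a polynomial in the Taylor coefficients $\partial_{\nu_1}\cdots\partial_{\nu_l}A_\nu(0)$, $l\ge1$, of the radial gauge potential. In a term of dimension $k\le d$, these are contracted with a tensor with $k+1\le D$ indices. Averaging over the group, we may assume that this tensor transforms with $\det\pi$.

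Reflections force each of the $D$ directions to occur an odd number of times, so $k=d$. Permutations then force the tensor to be totally antisymmetric. A factor with $l\ge2$ is symmetric in two indices and gives zero. A product of factors with $l=1$ has even dimension, while $d$ is odd. Hence $K_a=0$. \qed

\paragraph{Comparison with the continuum.}
Let $H_c$ be built from $\DD_c$ as $H$ is from $\DD$, in lattice units, and let $I=I_-\oplus I_+$. We view $I$ as multiplication by a matrix $I(x)$. For a continuum kernel $k$ we write $IkI^*$ for the lattice kernel $I(x)k(x,y)I(y)^*$. Put $\theta_1=1/(D+4)=2D\theta$.

\begin{lemma}\label{comp}
Let $\rho=2^h$, and let a field on $\mathbb R^D$ or on a torus of side $L\ge1/\rho$ be $h$-admissible with $\|\nabla F\|_\infty\le\rho^3$. If $\Lambda\ge\rho$ and $|\nabla^ku|\le\Lambda^k$ for $k\le2$, then
\begin{equation}\label{c1}
\|\phi(H/\rho)Iu-I\phi(H_c/\rho)u\|_\infty\le C\Lambda^2/\rho,\qquad\phi\in\FF .
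\end{equation}
Moreover, pointwise for the kernels,
\begin{equation}\label{c2}
\phi(H/\rho)=I\phi(H_c/\rho)I^*+O(\rho^{D+\theta_1}),\qquad\phi\in\FF_0 .
\end{equation}
\end{lemma}

\begin{proof}
The parametrix of Lemma \ref{prop} applies also to $R_c=(H_c-i\rho)^{-1}$, since $|\nabla_xU(x,y)|\le C\|F\|_\infty|x-y|$. So $\rho R_c$ is bounded on $L^\infty$. For $\phi\in\FF_0$, the kernels of $(H_c/\rho)^k\phi(H_c/\rho)$ with $k\le2$ are $O(\rho^D)$. By interior elliptic regularity, the kernel of $\phi(H_c/\rho)$ has covariant gradient $O(\rho^{D+1})$.

The commutator $[\nabla,H_c]$ is multiplication by a matrix linear in $F$. Commuting $\nabla$ through $R_c$ therefore gives $|\nabla^k\rho R_cu|\le C\Lambda^k$ for $k\le2$. Taylor's formula along segments and \eqref{nodes} give
\begin{equation}\label{cons}
\|(HI-IH_c)u\|_\infty\le C\|\nabla^2u\|_\infty .
\end{equation}
Now \eqref{c1} follows from $RI-IR_c=-R(HI-IH_c)R_c$ and partial fractions.

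For \eqref{c2} take $u(x)=\Lambda^D\beta(\Lambda(x-y))U(x,y)I(y)^*v$, where $\beta$ is a smooth bump of integral one and $v$ is a unit vector. Up to holonomies $1+O(\rho^2/\Lambda^2)$,
\[
Iu=\sum_{z,\omega}\Lambda^D\beta(\Lambda z)\,e^{ip_\omega z}\,T^{-z}\delta_yv .
\]
By the second identity in \eqref{fox} and by \eqref{linf},
\[
\phi(H/\rho)T^{-z}=\sum_{\omega'}e^{-ip_{\omega'}z}\phi(H/\rho)e^*_{\omega'}+O\big(|z|\rho^{D+1}(1+|h|)\big).
\]
Also $\sum_z\Lambda^D\beta(\Lambda z)e^{i(p_\omega-p_{\omega'})z}=\delta_{\omega\omega'}+O(\Lambda)$ and $\sum_\omega e_\omega^*=1$. So $\phi(H/\rho)Iu$ equals $\phi(H/\rho)\delta_yv$ up to $C\rho^D(\Lambda+(1+|h|)\rho/\Lambda)$. In the continuum, $\phi(H_c/\rho)u$ equals $\phi(H_c/\rho)(\cdot,y)I(y)^*v$ up to $C\rho^{D+1}/\Lambda$. The error in \eqref{c1} is here $C\Lambda^{D+2}/\rho$. With $\Lambda=\rho^{1-1/(D+3)}$ all errors are at most $C(1+|h|)\rho^{D+1/(D+3)}$.
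\end{proof}

\paragraph{The infrared propagator.}
Choose $h_1$ with $C_Aa\le2^{h_1}<2C_Aa$, where $C_A$ is so large that Lemma \ref{comp} applies to $A^a$ for all $h\ge h_1$. Let $g=\sum_{h>h_1}g^{(h)}$, and let $\chi_-,\chi_+$ be the diagonal blocks of $\chi(2^{-h_1}H)$. Then $g\DD=1-\chi_-$ and $\DD g=1-\chi_+$. In the continuum the two blocks of $\chi(2^{-h}H_c)$ coincide; we call them $\chi_h$.

To lift the zero modes, define $\Pi_a$ by $\bar\psi\Pi_a\psi=\sum_i\bar\Psi(\varphi_i)\Psi(\varphi_i)$. In lattice units $\Pi_a=I_+(a\Pi)I_-^*$ and $G_c=(\DD_c+a\Pi)^{-1}$. By ellipticity on the fixed torus, the kernel of $\chi_{h_1}G_c$ has $k$-th covariant derivatives $O(a^{d+k})$ for $k\le2$.

Put $\tilde G=g+I_-\chi_{h_1}G_cI_+^*$. We use \eqref{cons} and replace sums by integrals; the oscillating terms with $\omega\ne\omega'$ have relative size $O(a)$. This gives, pointwise,
\[
(\DD+\Pi_a)\tilde G-1=(I_+\chi_{h_1}I_+^*-\chi_+)+\Pi_ag+O(a^{D+1}).
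\]
The first term is $O(a^{D+\theta_1})$ by \eqref{c2}. The second is $O(a^{D+1})$ by \eqref{c1}, because the continuum analogue of $g$ annihilates the zero modes. There are $a^{-D}$ sites, so the right-hand side is a small operator. The row and column sums of $\tilde G$ are $O(1/a)$. Therefore $G=(\DD+\Pi_a)^{-1}$ exists, and
\begin{equation}\label{G}
\|G\|\le C/a,\qquad G-g=I_-\chi_{h_1}G_cI_+^*+O(a^{d+\theta_1})\quad\text{pointwise}.
\end{equation}
From $G-g=(\chi_--g\Pi_a)G=G(\chi_+-\Pi_ag)$ we also get
\[
G-g=\chi_-g-g\Pi_ag+(\chi_--g\Pi_a)\,G\,(\chi_+-\Pi_ag).
\]
Each term has Gram vectors of norm at most $Cb_{h_1}(z)$. For the first this is the argument of Lemma \ref{prop}. The second has fixed finite rank and is bounded by \eqref{l1}. In the third, the rows and columns of the outer factors have $\ell^2$ norm at most $Ca^{1/2}b_{h_1}(z)$, and $\|G\|\le C/a$.

Squares of Gram norms add when propagators are added, and $b_{h_1}/b_{h_*}\to0$. Hence, for small $a$, the propagator $g^{(\le h_*)}=G-\sum_{h>h_*}g^{(h)}$ has Gram vectors of norm at most $2C_0b_{h_*}(z)$. This constant does not depend on $A$. By \eqref{G} and \eqref{c2},
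\begin{equation}\label{IR}
g^{(\le h_*)}=I_-\chi_{h_*}G_cI_+^*+O(2^{(d+\theta_1)h_*})=I_-\chi_{h_*}G_cI_+^*+O(a^{d+\theta}).
\end{equation}

\paragraph{Proof of (i).}
Let $\EE$ be the expectation with propagator $G$, and set $\NN_a=\det(\DD+\Pi_a)\,\EE(e^{V^{(0)}})$. Then
\[
\br X_a=\frac{\EE(e^{V^{(0)}}Y)}{\EE(e^{V^{(0)}})},\qquad Y=e^{\sum_i\bar\Psi(\varphi_i)\Psi(\varphi_i)}X,
\]
and $Y$ is again a polynomial in finitely many smeared fields.

We integrate the scales above $h_*$ by Proposition \ref{flow} and Lemma \ref{tor}. We then integrate $g^{(\le h_*)}$ in one step, applying the proof of Lemma \ref{one} on the torus with $\kappa=0$. The only change is that the sum over a tree line now gives $L^D$. So each line has an extra factor
\[
\Xi=(2^{h_*}L)^D\le Ca^{-D\theta}.
\]
Since $\Xi\,2^{3h_*/4}\to0$, the series converges, and in particular $\NN_a\ne0$. Call $V^*$, $O^*$, $J^*$ the resulting potential, insertion and constant term. With $M=M_\mu(b)$,
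\begin{equation}\label{last}
\|V^*\|'_{h_*}\le C2^{3h_*/4},\qquad2^{dh_*}\|O^*-O_x(M)\|'_{h_*}+|J^*-\EE_{\le h_*}O_x(M)|\le C\,\Xi\,2^{(d+1/2)h_*}\le Ca^{d+\theta}.
\end{equation}

Let $\xi=\bar\eta\psi+\bar\psi\eta$ be a linear combination, with Grassmann coefficients, of the smeared fields occurring in $Y$. Shifting the integration variables by $\Phi=(G\eta,\bar\eta G)$ gives the exact formulas
\begin{align*}
\EE(e^{V^{(0)}+\xi})\big/\EE(e^{V^{(0)}})&=e^{\bar\eta G\eta+V^*(\Phi)},\\
\EE\big(e^{V^{(0)}+\xi}j^5_\mu(x;b)\big)\big/\EE(e^{V^{(0)}})&=e^{\bar\eta G\eta+V^*(\Phi)}\Big(\sum_{h>h_*}J^{(h)}_\mu+J^*+O^*(\Phi)\Big),
\end{align*}
where the $J^{(h)}_\mu$ are those of the torus. The coefficients of $\eta,\bar\eta$ are $O(a^{1+d/2})$. By \eqref{l1} and the Gram bound for $G-g$, those of $\Phi_z$ are at most $Cb_{h_1}(z)\le b_{h_*}(z)$. So \eqref{last} bounds the coefficients of $V^*(\Phi)$ and of $O^*(\Phi)-O_x(M)(\Phi)$.

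Next, \eqref{c1} and \eqref{G} give $GI_+f^a=I_-G_cf^a+O(a^{\theta_1-1})$, and similarly for $G^*$. Hence $\bar\eta G\eta$ equals its continuum value up to $O(a^{\theta_1})$. This proves \eqref{main1}.

For the current we use $e_\omega I_\pm u=e^{ip_\omega x}(S_\pm u)_\omega+O(\|\nabla u\|_\infty)$, and the fact that $M$ is diagonal in $\omega$. Then $a^{-d}O_x(M)(\Phi)$ equals, up to $O(a^{\theta_1})$, the continuum current $\bar\Psi\gamma_\mu\gamma_5b\Psi$ with both fields contracted with the sources. By \eqref{IR},
\[
\EE_{\le h_*}O_x(M)=-\tr\big[\gamma_\mu\gamma_5b\,(\chi_{h_*}G_c)(x,x)\big]+O(a^{d+\theta}).
\]
The sum of the $J_\mu^{(h)}$ is cancelled by $a^dK_a$ up to $O(a^{d+\theta})$, by \eqref{UV} and Lemma \ref{tor}.

Now put $b=\nabla_\mu\alpha$, sum over $x$ and $\mu$, and return to the unit torus. Replacing the sum by an integral costs $O(a^{-d}2^{Dh_*})=O(a^\theta)$. With $\hat\alpha=\alpha\gamma_5$ we have $\gamma_\mu\gamma_5\nabla_\mu\alpha=\{\DD_c,\hat\alpha\}$, so
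\begin{equation}\label{pre}
\br{\JJ_a(\alpha)X}_a=\EE_c\big({:}\bar\Psi\{\DD_c,\hat\alpha\}\Psi{:}\,Y\big)-\Tr\big(\{\DD_c,\hat\alpha\}\chi_{h_*}G_c\big)\br X_c+O(a^\theta).
\end{equation}
The colons exclude the self-contraction. The interaction no longer appears on the right.

Since $G_c\{\DD_c+\Pi,\hat\alpha\}G_c=\hat\alpha G_c+G_c\hat\alpha$, Wick's rule gives
\[
\EE_c\big({:}\bar\Psi\{\DD_c+\Pi,\hat\alpha\}\Psi{:}\,Y\big)=\EE_c(\delta_\alpha Y)=\br{\delta_\alpha X}_c+\EE_c\big(\bar\Psi\{\Pi,\hat\alpha\}\Psi\,Y\big).
\]
The self-contraction of $\bar\Psi\{\Pi,\hat\alpha\}\Psi$ is $-2\Tr\hat\alpha\Pi$. So the first term in \eqref{pre} equals $\br{\delta_\alpha X}_c-2\Tr(\hat\alpha\Pi)\br X_c$. The trace in the second term equals $2\Tr\hat\alpha(\chi_{h_*}-\Pi)$. The contributions of $\Pi$ cancel, and we obtain
\begin{equation}\label{pre2}
\br{\JJ_a(\alpha)X}_a=\br{\delta_\alpha X}_c-2\Tr(\hat\alpha\chi_{h_*})\br X_c+O(a^\theta).
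\end{equation}

The local index theorem \cite[Thm.~4.1]{BGV} states, for a flat metric, that $\tr_{\rm spin}\gamma_5e^{s\DD_c^2}(y,y)=q(y)+O(s)$ as $s\to0$, as an endomorphism of $E_y$. For $s\ge1$ the left-hand side is bounded. On the unit torus
\[
\chi_{h_*}=\frac1{(D+1)!}\int_0^\infty s^{D+1}e^{-s}\,e^{s(a2^{-h_*})^2\DD_c^2}\,ds ,
\]
and therefore
\begin{equation}\label{heat}
\Tr(\hat\alpha\chi_{h_*})=\int\tr\alpha q+O(a^{2\theta}).
\end{equation}
Inserting this in \eqref{pre2} and using \eqref{main1} gives \eqref{main2}. \qed

\section{Anomaly non-renormalization; infinite volume}

We now prove (iii). Where the family $tA^a$ is $h$-admissible, it is $h$-tame with $w\equiv1$ once $t$ is rescaled by $Ca2^{-h}$. For such $t$, and in particular for $t=0$ and every $h$, \eqref{f3} gives
\begin{equation}\label{dJ}
|\partial_t^kJ^{(h)}|\le C2^{dh}(a2^{-h})^k,\qquad k\le D .
\end{equation}
We set $\JJ^{(h)}(t)=a\sum_{x,\mu}J_\mu^{(h)}(x;\partial_\mu\alpha(ax))$, computed in the field $tA^a$.

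We first let $L\to\infty$ at fixed $a$. Integrate the scales down to $\rho=2^h\approx L^{\theta-1}$, using Lemma \ref{tor}, and the rest in one step as in \S4. At $t=0$ the last propagator has a Gram representation by Fourier sums. These converge to the corresponding integrals, so the Gram constant is at most $2C_0$ if $C_0$ was chosen large enough.

The boundary conditions give $\|H^{-1}\|\le CL$. Since $\chi(H/\rho)H^{-1}=(\rho R)^{D+2}H^{-1}(\rho R^*)^{D+2}$, each $t$-derivative of this propagator costs at most an extra factor $\Xi=(\rho L)^D$. A differentiated vertex also costs $\Xi$, through its tree line. The other vertices carry the small factor $\Xi\rho^{3/4}$. The last step thus contributes to the $n$-th derivative at most $C\rho^{d-n}\Xi^n$, with $C$ depending on $a$. This tends to zero, because $d-n\ge1$ and $nD\theta<1/4$. So the limit in \eqref{main3} exists and equals
\begin{equation}\label{sum}
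\sum_{h\le0}\partial_t^n\JJ^{(h)}(0),
\end{equation}
which converges by \eqref{dJ}.

Let $\theta'=\theta/(3n+1)$ and choose $h_2$ with $2^{h_2}\approx a^{1+\theta'}$. By \eqref{dJ}, the scales $h\le h_2$ contribute $O(a^{\theta'(d-n)})$ to \eqref{sum}. For the others we use the result for finite fields. Let $\tau=c_3a^{3\theta'}$ with $c_3$ small. For $|t|\le\tau$, Lemma \ref{comp} applies to $tA^a$ on all scales $h\ge h_2$. Define
\[
f(t)=\sum_{h>h_2}\JJ^{(h)}(t)-a^D\sum_{x,\mu}K_{a,\mu}\big(ax;\partial_\mu\alpha(ax)\big)+2t^n\int\alpha q-2\Tr(\hat\alpha\chi_{h_2}),
\]
where $K_a$ and $\chi_{h_2}$ are computed in the field $tA$, and $q$ in the field $A$.

By \eqref{UV}, the scales above $h_*$ cancel $K_a$ up to $O(a^\theta)$. By \eqref{f3} and \eqref{c2}, the scales $h_2<h\le h_*$ give, up to $O(a^\theta)$,
\[
-\Tr\Big(\{\DD_c,\hat\alpha\}\,\frac{\chi_{h_*}-\chi_{h_2}}{\DD_c}\Big)=-2\Tr(\hat\alpha\chi_{h_*})+2\Tr(\hat\alpha\chi_{h_2}).
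\]
The expansion \eqref{heat} is local, so it holds here too, uniformly in $t$. Hence $|f(t)|\le Ca^\theta$ for $|t|\le\tau$.

Differentiating the resolvents as in Lemma \ref{prop} gives $|\partial_t^k\Tr(\hat\alpha\chi_{h_2})|\le Ca^{\theta'(D-k)}$ for $k\le D$. Since $N=1$ and $K_a$ has dimension at most $2n-1$, it has degree less than $n$ in $t$. With \eqref{dJ} we get $|f^{(D)}(t)|\le Ca^{-\theta'}$. The interpolation inequality for derivatives on $[-\tau,\tau]$ yields
\[
|f^{(n)}(0)|\le C\big(\tau^{-n}a^\theta+\tau^{D-n}a^{-\theta'}\big)\le Ca^{\theta'}.
\]
Therefore \eqref{sum} equals $-2\,n!\int\alpha q+O(a^{\theta'})$, which is \eqref{main3}. \qed

\section{Conclusions}

For weak short-range interactions in $d\ge3$, the AB property of lattice fermions holds as a full anomalous Ward identity. It is valid in non-abelian external fields of any macroscopic strength and in every topological sector. The symmetry breaking terms survive only in the hopping counterterm, in the normalization of the current and in a local gauge invariant subtraction. The last is absent for Wilson fermions with hypercubic symmetry.

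Some restrictions remain. Time is discrete in our models, so the Hamiltonians of \cite{M20,GMP} are not literally included; they would need a separate treatment of large frequencies. The proof uses that the interaction is irrelevant, and so it does not apply to $d=1$. As in the earlier work in $d=3$, the dynamical photon has a mass of the order of the cut-off. The problem of removing this mass, raised in \cite{M20}, is not solved here.

\begin{thebibliography}{99}
\small

\bibitem{AB} S.~L. Adler, W.~A. Bardeen, Phys. Rev. {\bf 182} (1969) 1517.

\bibitem{NN} H.~B. Nielsen, M. Ninomiya, Phys. Lett. B {\bf 130} (1983) 389.

\bibitem{M20} V. Mastropietro, {\it Emergent Adler--Bardeen theorem}, arXiv:2001.00183.

\bibitem{GMP} A. Giuliani, V. Mastropietro, M. Porta, {\it Anomaly non-renormalization in interacting Weyl semimetals}, Commun. Math. Phys. {\bf 384} (2021) 997; arXiv:1907.00682.

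\bibitem{M21} V. Mastropietro, {\it Anomaly cancellation condition in lattice effective electroweak theory}, arXiv:2111.14442.

\bibitem{M23} V. Mastropietro, {\it Vanishing of the anomaly in lattice chiral gauge theory}, arXiv:2303.02790.

\bibitem{M22} V. Mastropietro, {\it Nonperturbative renormalization of the lattice Sommerfield vector model}, arXiv:2203.07652.

\bibitem{FMR} S. Fabbri, V. Mastropietro, B. Renzi, {\it Non-perturbative renormalization for lattice massive QED$_2$: the ultraviolet problem}, arXiv:2602.03705.

\bibitem{BMP} M. Bianchessi, V. Mastropietro, M. Porta, {\it Nonperturbative chiral anomaly cancellation and irrelevant operators}, arXiv:2609.19917.

\bibitem{PSS} M. Porta, G. Scola, H.~P. Singh, {\it Large scale dynamical response of interacting 1d Fermi systems}, arXiv:2509.08665.

\bibitem{tH} G. 't Hooft, Phys. Rev. D {\bf 14} (1976) 3432.

\bibitem{KS} L.~H. Karsten, J. Smit, Nucl. Phys. B {\bf 183} (1981) 103.

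\bibitem{Ke} W. Kerler, Phys. Rev. D {\bf 23} (1981) 2384.

\bibitem{SS} E. Seiler, I.~O. Stamatescu, Phys. Rev. D {\bf 25} (1982) 2177.

\bibitem{Ad} D.~H. Adams, Ann. Phys. {\bf 296} (2002) 131; J. Math. Phys. {\bf 42} (2001) 5522.

\bibitem{HLN} P. Hasenfratz, V. Laliena, F. Niedermayer, Phys. Lett. B {\bf 427} (1998) 125.

\bibitem{Lu} M. L\"uscher, Phys. Lett. B {\bf 428} (1998) 342.

\bibitem{Fu} K. Fujikawa, Phys. Rev. Lett. {\bf 42} (1979) 1195.

\bibitem{BOS} T. Balaban, M. O'Carroll, R. Schor, Commun. Math. Phys. {\bf 122} (1989) 233; J. Math. Phys. {\bf 32} (1991) 3199.

\bibitem{GM} G. Gentile, V. Mastropietro, Phys. Rep. {\bf 352} (2001) 273.

\bibitem{GMR} A. Giuliani, V. Mastropietro, S. Rychkov, {\it Gentle introduction to rigorous Renormalization Group: a worked fermionic example}, JHEP {\bf 01} (2021) 026.

\bibitem{Ka} L.~H. Karsten, Phys. Lett. B {\bf 104} (1981) 315.

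\bibitem{Wi} F. Wilczek, Phys. Rev. Lett. {\bf 59} (1987) 2397.

\bibitem{Fo} R.~H. Fox, Ann. of Math. {\bf 57} (1953) 547.

\bibitem{BGV} N. Berline, E. Getzler, M. Vergne, {\it Heat Kernels and Dirac Operators}, Springer, 1992.

\end{thebibliography}

\end{document}
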